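\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\def\ZZ{{\mathbf Z}}
\def\QQ{{\mathbf Q}}
\def\CC{{\mathbf C}}
\def\AAA{{\mathbf A}}
\def\PP{{\mathbf P}}
\def\cO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\cN{\mathcal{N}}
\def\cT{\mathcal{T}}
\def\cX{\mathcal{X}}
\def\frb{\mathfrak{b}}
\def\frm{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

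\begin{document}

\title{The largest log canonical threshold below one in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Koll\'ar conjectured that the largest log canonical threshold less than $1$ in $n$ variables is the sum of the reciprocals of the first $n$ Sylvester numbers. We prove this for $n=5$. The proof combines a procedure that removes one variable at a time with a bound for monodromy in terms of the volume of a valuation.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal{HT}_n$ be the set of log canonical thresholds of hypersurfaces in smooth complex varieties of dimension $n$. Shokurov conjectured that this set contains no strictly increasing sequence. With this problem in mind, Musta\c{t}\u{a} \cite{Mus} expressed the log canonicity of a Weierstrass polynomial in terms of a pair in one variable less. The new pair is in general not effective, which is the obstacle to iterating his construction. Shokurov's conjecture was later proved by other methods, in \cite{dFEM} for smooth varieties and in \cite{HMX} in general. In particular, $\mathcal{HT}_n$ has a largest element less than $1$, but these proofs do not say what it is.

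The expected answer involves the sequence defined by $u_0=1$ and $u_{j+1}=u_j(u_j+1)$, so that
$$u_1=2,\quad u_2=6,\quad u_3=42,\quad u_4=1806,\quad u_5=3263442.$$
The numbers $u_j+1$ form Sylvester's sequence, and $\sum_{j=0}^{n-1}\frac{1}{u_j+1}=1-\frac{1}{u_n}$.

\begin{conjecture}[Koll\'ar, see \cite{Kol1}, \cite{Kol2}, \cite{Kol3}]\label{conj}
The largest element of $\mathcal{HT}_n$ less than $1$ is $1-1/u_n$.
\end{conjecture}

Koll\'ar proved this for $n\leq 3$, using the geometry of log surfaces \cite{Kol1}. For recent work on gaps in that range of dimensions, see \cite{HS}. In arbitrary dimension, sharp bounds of this shape are known in toric geometry, where they come from Minkowski's theorem (see \cite{AKN} and \cite{Amb}). Our main result is the conjecture in dimension five.

\begin{theorem}\label{main}
If $f$ is a holomorphic function of five variables and $\lct_0(f)<1$, then
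$$\lct_0(f)\leq \frac12+\frac13+\frac17+\frac1{43}+\frac1{1807}=1-\frac{1}{3263442}.$$
\end{theorem}

Equality holds for $x_1^2+x_2^3+x_3^7+x_4^{43}+x_5^{1807}$. The singularity is not assumed to be isolated or nondegenerate. The same bound follows for ideals, by taking a general element, and the case $n=4$ of the conjecture follows by adding a suitable power of a new variable. We do not prove the conjecture for $n\geq 6$, nor its version for singular ambient varieties.

Let us describe the proof. A divisor computing the threshold gives a degeneration of $\AAA^5$ to a cone $Y$, and the Harder--Narasimhan slopes of the tangent sheaf of $Y$ take the place of the weights of the variables. When these slopes are not far from those of the extremal example, the function field of $Y$ is a tower of rational curves of small degree. In this range the root computation of \cite{Mus} can be iterated, provided one works with generalized pairs. Each step takes a bound $M$ for the denominators to roughly $M(M+1)$, and this is where Sylvester's recursion comes from.

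For the other slopes we use a result that holds in every dimension, Theorem~\ref{monodromy}. It bounds the denominators that control $1-\lct_0(f)$ in terms of the volume of the valuation. Its proof is modeled on the growth estimates for modules over the Weyl algebra in \cite{Ber}.

Several other ideas are borrowed. Bounding denominators by the rank of a rational local system is due to Fujino and Mori \cite{FM}. Bounding volumes by tangent slopes, through jets, appears in \cite{LZ} and \cite{BY}. A different inductive use of contacts of roots over a discrete valuation ring is made in \cite{BDY}. The pencils in \S 5 are familiar from the theory of log del Pezzo surfaces (see \cite{KM}), and Lemma~\ref{product} is the device used in \cite{Sou} for sums of unit fractions.

In \S 2 we construct the cone. The monodromy bound is proved in \S 3, and \S 4 treats the slopes. The inductive procedure is the subject of \S 5. We prove Theorem~\ref{main} in the last section.

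\section{Degeneration to a cone}

We work over $\CC$. By a \emph{valuation} of a function field we mean a nonnegative rational multiple of a divisorial valuation. Its restriction to a subfield is again of this kind. For a rational form $\theta$ of top degree we put $A_{\theta}(q\cdot\ord_P)=q(\ord_P(\theta)+1)$. This number is not changed by finite field extensions. If $\eta$ is a valuation of $L(y)$, then $A_{\theta\wedge dy/y}(\eta)\geq A_{\theta}(\eta|_L)$. Equality holds if $\eta$ is a \emph{Gauss extension}, that is, if $\eta(\sum h_iy^i)=\min_i\{\eta(h_i)+i\eta(y)\}$.

We fix $n\geq 4$ and $f\in\CC[x_1,\ldots,x_n]$, with
$$c=\lct_0(f)\in(1/2,1),\qquad \epsilon=1-c,$$
and we assume that the origin is a log canonical center of $(\AAA^n,f^c)$. In this case $c$ is computed by a Koll\'ar component $E$ over the origin. The associated graded ring $R$ of $\ord_E$ is finitely generated, and $Y=\Spec R$ is klt (see \cite{LX} for these facts). Let
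$$N=\ord_E(f),\qquad v=\tfrac1N\ord_E,\qquad \tau=v(\frm),$$
where $\frm$ is the ideal of the origin. We have $n\tau\leq c$, and we may assume that $v(x_n)=\tau$. We grade $R$ by the values of $v$, which we call \emph{weights}, and put
$$\vol=\lim_{\lambda\to\infty}\frac{n!\dim R_{\leq\lambda}}{\lambda^n},\qquad \delta=\tau\cdot\vol.$$
The initial form of a polynomial $h$ is denoted by $\bar h\in R$.

Let $\cX$ be the spectrum of $\bigoplus_{k\in\ZZ}\{h\mid \ord_E(h)\geq k\}t^{-k}$. Its fiber over $t=0$ is $Y$. The form $t^{-cN}dx_1\wedge\ldots\wedge dx_n$ generates the relative canonical sheaf. It therefore restricts to a form $\Omega$ of weight $c$ that has no zeros or poles on the smooth locus of $Y$. Since $Y$ is a log canonical place of $(\AAA^n\times\AAA^1,\dv(t)+c\dv(f))$, the pair $(\cX,Y+c\dv(t^{-N}f))$ is log canonical along $Y$. By adjunction, $(Y,c\dv(\bar f))$ is log canonical.

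We put $L_0=\CC(Y)$ and $A=A_{\Omega}$. The field $L_0$ is generated over $\CC(E)$ by one homogeneous element. By passing to a Gauss extension, we may thus replace any valuation by a $\CC^*$-invariant one, without changing its values on homogeneous elements and without increasing $A$.

If $\eta$ is invariant and $\lambda\in\QQ$, let $\eta[\lambda]$ be the invariant valuation whose value on an element $h$ of weight $\gamma$ is $\eta(h)+\lambda\gamma$. We have $A(\eta[\lambda])=A(\eta)+c\lambda$, and $\eta[\lambda]$ has a center on $Y$ for $\lambda\gg0$. It follows that
\begin{equation}\label{lc}
A(\eta)\geq c\cdot\eta(\bar f)\quad\text{for every valuation $\eta$ of $L_0$.}
\end{equation}
For $s\in[0,1]\cap\QQ$ we put
$$a^s(\eta)=A(\eta)+s\cdot\max\{0,-\eta(\bar f)\}.$$
By (\ref{lc}), we have $a^s\geq 0$ for $s\geq c$. Note that $a^s=1$ on the prime divisors of $Y$.

\begin{lemma}\label{weight}
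Let $z\in L_0$ be homogeneous of weight $\gamma>0$, and suppose that $a^{1-q}(\eta)\geq0$ for all $\eta$ that are trivial on $\CC(z)$. If $z$ vanishes to order $m\geq1$ along a prime divisor $P$ of $Y$, then $\gamma\geq m(q-\epsilon)$. In particular, $\gamma\geq q-\epsilon$.
\end{lemma}

\begin{proof}
The valuation $\eta_P=(\frac{\gamma}{m}\ord_P)[-1]$ is trivial on $\CC(z)$. It satisfies $A(\eta_P)=\frac{\gamma}{m}-c$ and $\eta_P(\bar f)\geq-1$, which gives the inequality. Such a divisor $P$ exists because $1/z\notin R$.
\end{proof}

\section{Denominators via twisted de Rham cohomology}

Let $d=n-1$ and $g=N\tau$, and let $G\subset Y$ be defined by $\bar x_n=1$. The open subset $\bar x_n\neq0$ of $Y$ is the quotient of $G\times\CC^*$ by a free action of $\mu_g$, hence $G$ has rational singularities.

The algebraic closure of $\CC(\bar x_n)$ in $L_0$ is generated by a root of $\bar x_n$. This root lies in $R$ by normality, and $\tau$ is the smallest positive weight in $R$. Therefore $\CC(\bar x_n)$ is algebraically closed in $L_0$, and $G$ is irreducible. We write $\cO(G)_{\leq\lambda}$ for the image of $R_{\leq\lambda}$, and $\Omega_G$ for the form on $G$ induced by $\Omega/d\log\bar x_n$.

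Fix a smooth, affine, $\mu_g$-stable, dense open subset $U$ of $G$. The hypersurface $t^{-g}x_n=1$ in $\cX$ has special fiber $G$, and its completion along $U$ is a trivial deformation of $U$. Setting $x_n=t^g$, we obtain an embedding
$$\cA=\CC[x_1,\ldots,x_d,t]\hookrightarrow\cO(U)[[t]].$$
We denote again by $v$ the $t$-adic order divided by $N$. The associated graded ring of $\cA$ is the domain $R[t]/(\bar x_n-t^g)$, whose piece of weight $\lambda$ is $\cO(G)_{\leq\lambda}$. This piece has the same dimension as $(R/\bar x_n)_{\leq\lambda}$, so that
\begin{equation}\label{length}
\dim_{\CC}\cA/(\cA\cap t^m\cO(U)[[t]])\sim\frac{\delta m^n}{N^d\,n!}.
\end{equation}

\begin{theorem}\label{monodromy}
Let $x'_1,\ldots,x'_d$ be such that $x'_i-x_i\in\CC[t^{\pm1},x_{i+1},\ldots,x_d]$ and $v(x'_i)\geq b_i$, where $b_i<1$. Put
$$\mu=\delta\cdot\prod_{i=1}^d(1-b_i).$$
Then $\mu\geq1$, and if $M$ is the largest integer whose Euler function satisfies $\phi(M)\leq\mu$, we have
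$$\epsilon\geq\frac{\tau}{M}\qquad\text{and}\qquad\tau\geq m\Big(\frac1M-\epsilon\Big)$$
for the multiplicity $m$ of any component of $\dv(\bar x_n)$.
\end{theorem}

The smoothness of $\AAA^n$ enters through the following lemma.

\begin{lemma}\label{bernstein}
For every $\kappa\in\CC$, the image of $\cO(G)\Omega_G$ in
$$H_{\kappa}=\Omega^d(U)/(d-\kappa\,d\bar f\wedge)\Omega^{d-1}(U)$$
has dimension at most $\mu$.
\end{lemma}

\begin{proof}
The form $\widetilde\Omega=t^{g-cN}dx_1\wedge\ldots\wedge dx_d$ generates $\Omega^d(U)[[t]]$ and reduces to $\Omega_G$. Define a $\CC((t))$-linear map
$$\Psi\colon\cO(U)((t))\to H_{\kappa}((t)),\qquad \Psi(h)=\big[h\cdot\exp(-\kappa(t^{-N}f-\bar f))\,\widetilde\Omega\big].$$
It does not decrease the $t$-adic order. The commuting operators $D_i=t^N\partial_i-\kappa\,\partial_if$, for $i\leq d$, preserve $\cA$, and $\Psi\circ D_i=0$. Hence for multi-indices $a$ and $e$ we have
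$$\Psi(x'^aD^eh)=(-t^N)^{|e|}\,\Psi(\partial^e(x'^a)\,h).$$
Since the $x'_i$ are triangular, $\partial^e(x'^a)$ is zero if $a<e$ lexicographically, and it equals $a!$ if $a=e$.

Suppose that $k$ elements of $\cO(G)\Omega_G$ are independent in $H_{\kappa}$. We can then find $l$ and $h_1,\ldots,h_k\in\cA\cap t^l\cO(U)[[t]]$ such that the $t^{-l}\Psi(h_j)$ are independent modulo $t$. Consider the map
$$\cA\to\prod_aH_{\kappa}[[t]]/(t^m),\qquad h\mapsto\big(t^{-\lfloor N\sum a_ib_i\rfloor}\Psi(x'^ah)\big)_a.$$
It vanishes on $\cA\cap t^m\cO(U)[[t]]$. The images of the elements $t^pD^eh_j$ are in echelon form. The rank of the map is therefore at least
$$k\sum_e\max\Big\{0,\,m-l-1-N\sum_ie_i(1-b_i)\Big\}\sim\frac{k\,m^n}{N^d\,n!\prod_i(1-b_i)}.$$
Comparing with (\ref{length}) gives $k\leq\mu$.
\end{proof}

We will use the following standard fact. Let $Z\to T$ be a dominant morphism of smooth varieties, and $P$ a prime divisor over $T$. Let $\theta=\omega\wedge\theta_T$ be a regular top form on $Z$, where $\theta_T$ is a top form on $T$ with a simple pole along $P$. Assume that $A_{\theta}(\eta)\geq0$ whenever $\eta$ is trivial on $\CC(T)$, so that $\omega$ is logarithmic on the general fiber. Put
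$$\alpha=\min\{A_{\theta}(\eta)\mid\eta|_{\CC(T)}=\ord_P\}.$$
Consider a general disc transverse to $P$, with coordinate $\sigma$. After semistable reduction, $\sigma^{-\alpha}\omega$ is a nowhere vanishing section of the direct image of the relative log canonical sheaf. This sheaf is a subbundle of Deligne's canonical extension of the middle cohomology of the fibers (see \cite[Theorem 3.1]{Fuj}).

Hence $\exp(2\pi i\alpha)$, up to inversion, is an eigenvalue of the local monodromy on any local subsystem that contains the class of $\omega$. If this subsystem is defined over $\QQ$, then its rank is at least $\phi$ of the denominator of $\alpha$.

\begin{proof}[Proof of Theorem~\ref{monodromy}]
Since $c>1/2$, the divisor of $\bar f$ is reduced. It has a component $P_0$ not contained in $\dv(\bar x_n)$, since otherwise $\bar x_n/\bar f$ would be an element of $R$ of negative weight. In particular, the map $(\bar x_n,\bar f)$ is dominant.

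We apply the above fact to this map, restricted to a smooth open subset, with $\theta=\Omega/\bar f$ and $\theta_T=d\log\bar x_n\wedge d\log\bar f$. The hypothesis holds by (\ref{lc}). For $(p,r)$ equal to $(0,-1)$, $(0,1)$, or $(-1,0)$, let
$$\alpha(p,r)=\min\{A(\eta)-\eta(\bar f)\mid\eta(\bar x_n)=p,\ \eta(\bar f)=r\}.$$
We may take the minimum over invariant valuations. These restrict to the toric valuation with weights $(p,r)$, so $\alpha(p,r)$ is the number attached above to the corresponding divisor. Using (\ref{lc}), the divisor $P_0$, and the shift $\eta\mapsto\eta[-1]$, we get
\begin{equation}\label{three}
\alpha(0,-1)\geq\epsilon,\qquad\alpha(-1,0)\geq0\geq\alpha(0,1),\qquad\epsilon=\tau\,\alpha(-1,0)-\alpha(0,1).
\end{equation}

Suppose that these three numbers have denominators at most $M$. The last relation then gives $\epsilon\geq\tau/M$. We also have $\alpha(0,-1)\geq1/M$, so Lemma~\ref{weight} applies to $\bar x_n$ with $q=1/M$. It is thus enough to find a rational local subsystem of rank at most $\mu$ that contains the class of $\omega$.

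Consider the Gauss--Manin system of $\bar f\colon U\to\AAA^1$,
$$\mathcal{H}^0\bar f_+\cO_U=\Omega^d(U)[\partial]/(d-\partial\,d\bar f\wedge)\Omega^{d-1}(U)[\partial].$$
Let $\cN$ be the image in it of $\mathcal{H}^0\bar f_+\cO_{\widetilde G}$, where $\widetilde G\to G$ is a resolution that is an isomorphism over $U$. This is a regular holonomic $\cD$-module whose perverse sheaf is defined over $\QQ$.

We claim that $\cN$ is the $\CC[\partial]$-span of $\cO(G)\Omega_G$. These forms extend to $\widetilde G$, so they lie in $\cN$. Conversely, the decomposition theorem shows that $\cN$ is the image of the direct image of the intersection complex of $G$. Embed $G$ in an affine space, and regard the intersection complex as a right $\cD$-module. It is the unique simple submodule of the direct image of $\omega_U$, hence it lies in the submodule generated by $\cO(G)\Omega_G$. The top twisted de Rham cohomology of the latter is spanned over $\CC[\partial]$ by $\cO(G)\Omega_G$, and the claim follows. By Lemma~\ref{bernstein}, applied for general $\kappa$, the Fourier transform of $\cN$ has generic rank at most $\mu$.

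Let $\cN_0\subseteq\cN$ be the submodule generated by $\Omega_G$. On the fibers this generator gives the class of $\omega=\pm\Omega_G/d\bar f$. A homomorphism $\cN_0\to\cO_{\AAA^1}$ takes it to a polynomial that is a period of $\omega$. Since $\alpha(0,-1)>0$, all periods tend to $0$ at infinity, so the homomorphism is zero.

Let $\cN_1\subseteq\cN$ be the sum of the ${\rm Aut}(\CC)$-conjugates of $\cN_0$, defined through the Riemann--Hilbert correspondence. It is defined over $\QQ$, and again ${\rm Hom}(\cN_1,\cO_{\AAA^1})=0$. For a regular holonomic module on $\AAA^1$, the index $\dim\ker\partial-\dim{\rm coker}\,\partial$ equals the generic rank minus the generic rank of the Fourier transform, and it is invariant under duality (see \cite{Mal}). Since $\partial$ is injective on the dual of $\cN_1$, the generic rank of $\cN_1$ is at most $\mu$.

Finally, $\cN_1$ is stable under $\mu_g$, because $\Omega_G$ is an eigenform. Using the $\CC^*$-action, its local system therefore extends over an open subset of the $(\bar x_n,\bar f)$-plane. This is the required subsystem.
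\end{proof}

\section{The slopes of the tangent sheaf}

Let $\overline Y=\Proj R[t]$, let $E_{\infty}=\overline Y\smallsetminus Y$, and let $H=NE_{\infty}$. An element of $R$ of weight $\lambda$ has polar divisor $\lambda H$. We put $\deg(D)=(D\cdot H^{n-1})/(H^n)$. The sheaf $\cT=T_{\overline Y}(-\log E_{\infty})$ has degree $c$, as one sees from $\Omega$.

From now on, all subfields $L\subseteq L_0$ are algebraically closed in $L_0$. Let $\cG_L\subseteq\cT$ be the subsheaf of vector fields that annihilate $L$, and put
$$r(L)=1-\deg(\cG_L).$$
Choose a resolution of $\overline Y$ on which $\bar f$ and the fibration defined by $L$ are morphisms, and let $W$ be the generic fiber of this fibration. Let $\Delta_W$ be the sum of the prime divisors of $W$ that are not divisors on $Y$. We assume that it has simple normal crossings. If $F$ is a general fiber of $\bar f$, then
$$D^s_W:=\sum_{P\subseteq\Delta_W}a^s(P)P\ \sim_{\QQ}\ K_W+\Delta_W+sF.$$

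\begin{proposition}\label{positivity}
If $D_W^s$ is pseudo-effective, then $r(L)\geq1-s$.
\end{proposition}

\begin{proof}
Write the fibration as $\pi\colon\mathcal W\to Z$. After flattening, we may assume that the $\pi$-exceptional divisors are exceptional over $\overline Y$. By \cite[Theorem 3.4]{CP}, if $\Delta$ is a simple normal crossing boundary and $K_{\mathcal W}+\Delta$ is pseudo-effective on the general fiber, then $K_{\mathcal W/Z}+\Delta^{\rm hor}-{\rm Ram}(\pi)$ is pseudo-effective. Take $\Delta=\Delta_W+sF$ and push forward to $\overline Y$. We find that $sH-c_1(\cG_L)$ has nonnegative degree.
\end{proof}

We will use Koll\'ar's theorem \cite[\S 5]{Kol1} in the following form. A coefficient is \emph{standard} if it equals $1$ or $1-1/m$. Let $j\leq3$, and let $I_j$ be the open interval $(1-1/u_j,1)$.
\begin{enumerate}
\item[a)] On a log canonical pair of dimension at most $j$ with standard coefficients, no effective $\QQ$-Cartier Weil divisor has threshold in $I_j$.
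\item[b)] If $(S,\Delta)$ is a projective log canonical pair of dimension at most $j-1$, with $K_S+\Delta\equiv0$, and all coefficients are standard or in $I_j$, then none is in $I_j$.
\end{enumerate}

\begin{corollary}\label{low}
We always have $r(L)\geq\epsilon$. If $L_0$ has transcendence degree $j\leq3$ over $L$, then $r(L)\geq1/u_j$.
\end{corollary}

\begin{proof}
The first assertion holds because $D_W^c$ is effective. For the second, it is enough to show that $D_W^s$ is pseudo-effective for every rational $s\in I_j$.

If it is not, the minimal model program gives a Mori fiber space. On its general fiber $\Phi$, the pair $(\Phi,\Delta+sF)$ is log canonical and $K_{\Phi}+\Delta+sF$ is anti-ample. Since $D_W^c$ is effective, $F$ is ample on $\Phi$, and $K_{\Phi}+\Delta+\sigma F\equiv0$ for some $\sigma\in(s,c]$. Moreover $\Delta\neq0$, since it supports the polar divisor of $\bar f$.

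If $\Phi$ is a curve, this gives $\sigma\leq1/2$, a contradiction. Otherwise $(\Phi,\Delta+\sigma F)$ is log canonical by a). Apply adjunction to the normalization of a component of $\Delta$. The resulting coefficients are standard or of the form $1-(1-\sigma)/m$, and the second kind occurs since $F$ is ample. This contradicts b).
\end{proof}

Let $w_1\geq\ldots\geq w_n$ be the Harder--Narasimhan slopes of $\cT$, repeated according to rank, and put
$$r_j=1-(w_1+\ldots+w_j).$$
Suppose that $w_j>\max\{0,w_{j+1}\}$. The piece of rank $j$ of the filtration is then closed under the Lie bracket, and its leaves are algebraic by \cite[Theorem 1.1]{CP}. Hence it equals $\cG_{L_j}$ for a $\CC^*$-stable subfield $L_j$, with $r(L_j)=r_j$. An element $h\in R$ of weight $\lambda<w_j$ lies in $L_j$, because $dh$ defines a map $\cG_{L_j}\to\cO(\lambda H)$, which has to vanish.

We have
\begin{equation}\label{budget}
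r_j\geq\epsilon\ \text{ for all }j,\qquad r_1\geq\tfrac12,\quad r_2\geq\tfrac16,\quad r_3\geq\tfrac1{42}.
\end{equation}
Indeed, the smallest $r_j$ occurs at the last positive slope, where Corollary~\ref{low} applies. If $j\leq3$ and $w_j>w_{j+1}$, we apply the corollary again. If $w_j=0$, then $r_j=r_{j-1}$, and if $w_j=w_{j+1}$, then $r_j\geq r_{j-1}/2$.

\begin{proposition}\label{volume}
{\rm i)} If $w_n>0$, then $\vol\leq1/(w_1\cdots w_n)$.

{\rm ii)} If $\tau<w_{n-1}$, then $w_n\leq\tau$, $L_{n-1}=\CC(\bar x_n)$, and $\delta\leq1/(w_1\cdots w_{n-1})$. In Theorem~\ref{monodromy} we may then take $b_i=w_{n-1}$ for all $i$.
\end{proposition}

\begin{proof}
Let $\cG$ be a piece of the filtration, of rank $j$ and with positive slopes. Let $h_1,\ldots,h_k\in R$ have weights $\lambda_i$ and be linearly independent over the field of functions annihilated by $\cG$. For $m\gg0$, their $m$-jets along $\cG$ give a generically injective map from $\bigoplus_i\cO(-\lambda_iH)$ to a sheaf filtered by the ${\rm Sym}^l(\cG^{\vee})$.

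Restrict this map to a general complete intersection curve of large degree, which preserves the slopes of $\cG$. The semistable factors of the symmetric powers have slopes $-\sum_{i\leq j}a_iw_i$, with $a\in\ZZ_{\geq0}^j$. Hence $\sum_i\lambda_i$ is at least the sum of the $k$ smallest numbers $\sum a_iw_i$. In particular, if an independent sequence has asymptotically $V\lambda^j/j!$ members of weight at most $\lambda$, then $V\leq1/(w_1\cdots w_j)$. Taking a homogeneous basis of $R$ gives i).

In ii), the nonzero map $d\bar x_n\colon\cT\to\cO(\tau H)$ shows that $w_n\leq\tau$ and $\bar x_n\in L_{n-1}$. The bound for $\delta$ follows by taking a homogeneous basis of $R$ over $\CC[\bar x_n]$. Finally, subtract from each $x_i\in\cA$ a polynomial in $t$ so that its leading term is not constant on $G$. Its valuation is then at least $w_{n-1}$.
\end{proof}

\begin{lemma}\label{product}
Let $w_1\geq\ldots\geq w_j>0$, and let $w_1^*,\ldots,w_j^*$ be positive. If $\sum_{i=l}^jw_i\geq\sum_{i=l}^jw_i^*$ for every $l$, then $\prod w_i\geq\prod w_i^*$.
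\end{lemma}

\begin{proof}
We have $\sum\log(w_i^*/w_i)\leq\sum(w_i^*-w_i)/w_i$, which is nonpositive by summation by parts.
\end{proof}

We also need bounds for the volume that do not involve the small slopes.

\begin{lemma}\label{derivatives}
Let $n=5$. We have $\vol\leq\frac{5}{c}\tau^{-4}$. If $w_1\leq1/3$ and $c>2/3$, then
$$\vol\leq\frac5c\cdot\frac4{c-1/3}\cdot\frac3{c-2/3}\cdot\tau^{-2}.$$
\end{lemma}

\begin{proof}
Suppose that $w_1\leq1/3$. If the largest amount by which $\partial_i$ lowers $v$ is $\lambda$, then its leading term is a nonzero section of $\cT(-\lambda H)$, so $\lambda\leq1/3$. Hence $v(\partial^af)\geq1-|a|/3$.

For $k$ divisible enough, let $\frb$ be generated by $\frm^{k/\tau}$ and by the $(\partial^af)^{k/(1-|a|/3)}$ with $|a|\leq2$. Consider the normalized mixed multiplicities $e_i=e(\frb^{[i]},\frm^{[5-i]})/k^i$. We have $e_0=1$ and $\vol\leq e_5$.

Let $Z$ be cut out by $i-1$ general elements of $\frb$. By the formula for degree functions \cite{Ree}, the ratio $e_i/e_{i-1}$ is a weighted mean of the numbers $\nu(\frb)/(k\nu(\frm))$, where $\nu$ runs over the Rees valuations of $\frm$ on the components of $Z$. Normalize such a $\nu$ by $\nu(\frb)=k$, and put $\rho=\nu(\frm)$. We have $\rho\geq\tau$ and $\nu(\partial^af)\geq1-|a|/3$.

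In general linear coordinates, $\nu$ restricts to $\rho\cdot\ord_0$ on $\CC(x_i,\ldots,x_5)$. Translation in the first $i-1$ coordinates gives a generically finite map $Z\times\AAA^{i-1}\to\AAA^5$. Consider the Gauss extension of $\nu$ that gives weight $1/3$ to the new variables. It induces a valuation over the origin with log discrepancy $(6-i)\rho+(i-1)/3$, and its value on $f$ is at least $1$ by Taylor's formula. Therefore $(6-i)\rho+(i-1)/3\geq c$.

We use this for $i\leq3$, and $\rho\geq\tau$ for $i=4,5$, to get the second bound. For the first one, we omit the derivatives from $\frb$ and use $\rho\geq\tau$ for all $i\geq2$.
\end{proof}

The last lemma of this section provides better coordinates when $w_3$ is much larger than $w_4$.

\begin{lemma}\label{coordinates}
Let $n=5$ and $2\tau<w_4<w\leq w_3$, and let $k=\lfloor w/(w_4-\tau)\rfloor$. After permuting $x_1,\ldots,x_4$, we may take in Theorem~\ref{monodromy}
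$$b_4=w_4,\qquad b_i=w-e_i\quad(1\leq i\leq3),$$
where $e_i\geq0$ and $e_1+e_2+e_3\leq\binom k2\tau$. If $\dv(\bar x_5)$ is reduced, we may take all $e_i=0$.
\end{lemma}

\begin{proof}
Subtract polynomials in $t$ so that the leading terms of $x_1,\ldots,x_4$ are not constant on $G$. We may assume that $\beta=v(x_4)$ is the smallest of their valuations. It is then the smallest $\lambda$ with $\cO(G)_{\leq\lambda}\neq\CC$. We have $\beta\geq w_4$, and we may assume that $\beta<w$.

Let $S$ be the algebraic closure of $\CC[\bar x_4]$ in $\cO(G)$. Since $R_{<w}\subseteq L_3$, it contains $\cO(G)_{<w}$. It is the ring of a smooth affine curve with an action of $\mu_g$.

We claim that this curve is $\AAA^1$. Otherwise it has a nonzero logarithmic $1$-form, which we take to be an eigenform. This extends to a relative form of some weight $\lambda\in[0,\tau)$ on $Y\smallsetminus\dv(\bar x_5)$. The sections of $\cG_{L_4}$ are tangent to $E_{\infty}$ and to the components of $\dv(\bar x_5)$, so contraction with this form gives a nonzero map $\cG_{L_4}\to\cO(\lambda H)$. This is impossible, since $\tau<w_4$. Hence $S=\CC[z]$, where $z$ is an eigenfunction.

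An eigenfunction $h$ on $G$ has homogeneous extensions to $L_0$, whose weights fill a coset of $\tau\ZZ$. The extension of weight $\lambda$ lies in $R$ if and only if $\lambda\geq-\eta_P(h)$ for all components $P$ of $\dv(\bar x_5)$, with $\eta_P$ as in Lemma~\ref{weight}. Put $\omega=\max_P\{-\eta_P(z)\}$. For an eigenpolynomial in $z$ of degree $j$, the least possible weight $d_j$ thus satisfies
$$j\omega\leq d_j<j\omega+\tau.$$
If $\dv(\bar x_5)$ is reduced, then $d_j=j\omega$.

Since $d_1\geq w_4$, we have $\omega>w_4-\tau>\tau$. It follows that the $d_j$ are increasing, so $\beta=d_1$ and $\bar x_4$ is linear in $z$. The difference $jd_1-d_j$ is a multiple of $\tau$ smaller than $j\tau$. Comparing associated graded spaces, we see that the $\CC[t]$-module
$$Q=\cA/(\CC[x_4,t]+\{h\mid v(h)\geq w\})$$
has length at most $N\sum_{j\leq k}(jd_1-d_j)\leq N\binom k2\tau$. It is zero in the reduced case.

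Let $Ne_i$ be the least exponent such that $t^{Ne_i}x_i$ lies in the submodule of $Q$ generated by the $x_j$ with $i<j\leq3$. The sum of these exponents is at most the length of $Q$. Dividing the corresponding relation by $t^{Ne_i}$ gives $x_i'$.
\end{proof}

\section{Removing one variable at a time}

We say that a function on the valuations of a function field is \emph{admissible} if it is the log discrepancy function of a pair $(Z,B)$, where $Z$ is a smooth projective model, $B$ is a $\QQ$-divisor that need not be effective, and
$$K_Z+B+\Theta\sim_{\QQ}0$$
for some nef $\QQ$-divisor $\Theta$. We need the following case of the canonical bundle formula for generalized pairs \cite[Theorem 1.4]{Fil}: if $a$ is admissible on $L(z)$, and its values at the closed points of $\PP^1_L$ lie in $[0,1]$, then $\nu\mapsto\min\{a(\eta)\mid\eta|_L=\nu\}$ is admissible on $L$.The functions $a^s$ are admissible on $L_0$, with $\Theta=sF$. Let $y$ be a new variable. The pencil spanned by $\bar f$ and $y$ shows in the same way that
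$$\widetilde a(\eta)=A_{\Omega\wedge dy/y}(\eta)-\min\{\eta(\bar f),\eta(y)\}$$
is admissible on $L_0(y)$. For $L\subseteq L_0$, we define $a^s_L$ on $L$ and $\widetilde a_L$ on $L(y)$ by taking the infimum over all extensions of a given nontrivial valuation.

The following properties are immediate. The function $a_L^s(\nu)$ is concave and nondecreasing in $s$. The value of $\widetilde a_L$ on the Gauss extension of $\nu$ that gives weight $0$ to $y$ is $a_L^1(\nu)$. By (\ref{lc}), we have $\widetilde a_L(\nu)\geq-\epsilon\,\nu(y)$. Finally, $\widetilde a_L\leq1$ at the closed points of the $y$-line over $L$ other than $0$ and $\infty$.

\begin{definition}
A subfield $L\subseteq L_0$ is \emph{$(q,M)$-good}, where $0<q\leq1$ is rational, if the following conditions hold.
\begin{enumerate}
\item[i)] For every rational $s\in[1-q,1]$, the function $a_L^s$ is admissible, and $a^s(\eta)\geq0$ for all $\eta$ that are trivial on $L$.
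\item[ii)] The function $\widetilde a_L$ is admissible, and its values on $\ZZ$-valued valuations have denominators at most $M$.
\end{enumerate}
\end{definition}

The field $L_0$ is $(1,1)$-good. If $L$ is $(q,M)$-good, then $r(L)\geq q$ by Proposition~\ref{positivity}. Note also that if $\widetilde a_L$ is linear on a two-dimensional cone of monomial valuations, then its two coefficients have a common denominator at most $M$. Indeed, the least common denominator is attained at some lattice point of the cone.

\begin{lemma}\label{concave}
Let $L$ be $(q,M)$-good, and let $\nu$ be a $\ZZ$-valued valuation of $L$ with $a_L^{1-q}(\nu)\geq-b$, where $b\geq1$. Put $a=\max\{a_L^1(\nu),1/M\}$. Then $a_L^s(\nu)\geq0$ whenever $1-s\leq qa/(a+b)$.
\end{lemma}

\begin{proof}
If $a_L^1(\nu)>0$, then it is equal to $a$, and the assertion follows from concavity.

Suppose that $a_L^1(\nu)=0$. Let $\psi(p)$ be the value of $\widetilde a_L$ on the Gauss extension of $\nu$ that gives weight $-p\leq0$ to $y$. These valuations are monomial at the intersection of the divisor of $\nu$ with $y=\infty$, on a model of the form $Z\times\PP^1$. The other divisors through this intersection have nonnegative coefficients. The multiplicities of an effective divisor, and those of the nef part, are concave in $p$. Hence $\psi$ is convex.

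We have $\psi(0)=0$ and $\psi(p)\geq\epsilon p$. The initial slope is therefore at least $1/M$, and $\psi(p)\geq p/M$ for all $p$. If $\eta$ extends $\nu$ and $p=\max\{0,-\eta(\bar f)\}$, then $a^s(\eta)\geq\psi(p)-(1-s)p$. This is nonnegative, since $1-s\leq1/M$.
\end{proof}

We say that $L'$ is a \emph{step} from $L$ if $L=L'(z)$ and $a_L^1\leq1$ at all closed points of $\PP^1_{L'}$.

\begin{proposition}\label{step}
Let $L$ be $(q,M)$-good, and let $L'$ be a step from $L$. There is an integer $T$, with $1\leq T\leq M$, such that $L'$ is $(q',M')$-good for
$$q'=\frac{qT}{M+T},\qquad M'=M\cdot\max\Big\{\frac{T_1+T_2}{\gcd(T_1,T_2)}\ \Big|\ 1\leq T_1\leq T,\ 0\leq T_2\leq M\Big\}.$$
\end{proposition}

\begin{proof}
For $s\geq1-q$, admissibility gives $\sum_P(1-a_L^s(P))\deg(P)\leq2$ on $\PP^1_{L'}$, and all terms are nonnegative. Hence $a_L^{1-q}\geq-1$ everywhere, and $a_L^{1-q}$ is negative at no more than one point, which is rational. We choose $z$ so that this point, if it exists, is $\infty$. Put
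$$m=1+a_L^1(\infty)\leq2,\qquad T=\max\{1,\lfloor M(m-1)\rfloor\}.$$
By Lemma~\ref{concave}, the values of $a_L^s$ on $\PP^1_{L'}$ lie in $[0,1]$ for $s\geq1-q'$. So do the values of $\widetilde a_L$ on $\PP^1_{L'(y)}$. The canonical bundle formula now gives everything except the bound for the denominators.

Fix a normalized divisorial valuation $\nu$ of $L'(y)$, and a top form $\theta$ on this field with a simple pole at $\nu$. Over the valuation ring of $\nu$, a model for $\widetilde a_L$ is a regular surface with generic fiber $\PP^1$. On such a surface a multiple $\ell\Theta$ of the nef part is globally generated, by \cite[Theorem 12.1]{Lip}. For suitable $\ell$ we thus get functions $g_j$ such that
$$\widetilde a_L(\eta)=A_{dz\wedge\theta}(\eta)-\tfrac1{\ell}\min_j\eta(g_j)$$
for all $\eta$ with center on this surface. Looking at the generic fiber, we see that the $g_j$ are polynomials in $z$ of degree at most $\ell m$.

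We pass to a complete unramified extension $K$ with algebraically closed residue field. Let $h$ be a linear combination of the $g_j$ whose coefficients are new variables of weight $0$. Every extension of $\nu$ to $L(y)$ comes from a disc $\{\nu(z-\alpha)\geq\rho\}$, with $\alpha\in\overline K$ and $\rho\in\QQ$. The value of $\widetilde a_L$ on it is
\begin{equation}\label{roots}
\rho-\frac1{\ell}\sum_{h(\beta)=0}\min\{\rho,\nu(\alpha-\beta)\}+{\rm const}.
\end{equation}
Define the \emph{mass} of a disc as the number of roots of $h$ in it, divided by $\ell$.

Take a disc that minimizes (\ref{roots}), and enlarge it as long as it remains minimal. If this never stops, the minimum is the constant term of a linear piece with $\alpha=0$, and its denominator is at most $M$. Otherwise we reach a minimal disc of mass greater than $1$. Since the total mass is at most $2$, this disc is Galois stable. By averaging, it has a center $\alpha\in K$.

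For this $\alpha$, the minimum is attained where two linear pieces meet, say
$$\frac{p_1-T_1\rho}{i_1}\qquad\text{and}\qquad\frac{p_2+T_2\rho}{i_2}.$$
Here all coefficients are integers, and $1\leq i_1,i_2\leq M$. Since masses lie in $[0,m]$, we have $1\leq T_1\leq i_1(m-1)$ and $0\leq T_2\leq i_2$. The common value is $(T_2p_1+T_1p_2)/(T_2i_1+T_1i_2)$, whose denominator is at most $M'$.
\end{proof}

\begin{example}\label{table}
One step from $L_0$ gives a $(\frac12,2)$-good field, and two steps give a $(\frac16,6)$-good field. After a third step we may take
$$\begin{array}{c|cccc}
T&1,2&3&4&5,6\\ \hline
(q,M)&(\frac1{42},42)&(\frac1{18},48)&(\frac1{15},54)&(\frac5{66},66).
\end{array}$$
\end{example}

We now show that steps exist when the slopes are large enough.

\begin{proposition}\label{existence}
Let $L$ be $(q,M)$-good, and let $L''\subset L$.

{\rm i)} If $L/L''$ has transcendence degree one and $r(L'')<q\frac{M+1}{2M+1}$, then $L''$ is a step from $L$.

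{\rm ii)} If $L/L''$ has transcendence degree two and $r(L'')<\frac{q}{2M+1}$, then there is a step from $L$ that contains $L''$.
\end{proposition}

\begin{proof}
Choose a rational $s$ such that $1-s$ lies strictly between $r(L'')$ and the stated bound. Let $S$ be a smooth projective model of $L$ over $L''$. We choose it so that every prime divisor of $Y$ whose valuation is trivial on $L''$, but not on $L$, dominates a prime divisor of $S$. We call the divisors of $S$ obtained in this way \emph{finite}. They satisfy $a_L^1\leq1$, and all but finitely many divisors are finite.

Let $\Delta$ be the sum of the prime divisors that are not finite or that have $a_L^s<0$. On a high enough model we have
$$D:=\sum_{P\subseteq\Delta}a_L^s(P)P\equiv K_S+\Delta+B+\Theta,$$
where $\Delta+B$ is a simple normal crossing boundary and $\Theta$ is nef. The log discrepancy of $(S,\Delta+B)$ at $\nu$ is $a_L^s(\nu)-\nu(D)$, and it is nonnegative. Moreover, finite divisors have nonpositive coefficients in $D$, and $a^s\geq0$ on the valuations that are trivial on $L$. It follows that $D_W^s$ is at least the pull-back of $D$, for any model $W$ of $L_0/L''$ that maps to $S$. By Proposition~\ref{positivity}, the divisor $D$ is not pseudo-effective.

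In case i), this means that $\deg(D)<0$. Hence $S=\PP^1$, and $\Delta$ is a single rational point $P$ with $a_L^s(P)<0$. The degree formula gives $a_L^{1-q}(P)\geq-1$. Lemma~\ref{concave} then gives $a_L^1(P)<1+1/M$, and so $a_L^1(P)\leq1$.

In case ii), it is enough to find a pencil with generic member $\PP^1$, all of whose points are finite divisors except for one rational point $P$, with $a_L^s(P)\leq1$. Indeed, we then have $a_L^{1-q}(P)\geq-1$ as before, and concavity gives
$$\Big(1-\frac{1-s}{q}\Big)\big(1+a_L^1(P)\big)\leq2.$$
Again $a_L^1(P)<1+1/M$, so the base of the pencil is a step.

Run a $D$-minimal model program over $L''$. Since $\Theta$ stays nef, it is also a $(K_S+\Delta+B)$-program. It ends with a Mori fiber space $S'$, with $(S',\Delta')$ dlt, where primes denote push-forwards. For every valuation $\nu$ we have
\begin{equation}\label{compare}
a_L^s(\nu)\leq A_{(S',\Delta')}(\nu)+\nu(D').
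\end{equation}
If $S'$ is fibered over a curve, then $D'$ is negative on the fibers. They therefore meet $\Delta'$ exactly once, at a divisor $P$ with $a_L^s(P)<0$, and we are done.

Suppose now that $S'$ has Picard number one. Since $-(K_{S'}+\Delta')$ is ample, adjunction shows that each geometric component of $\Delta'$ meets the rest of $\Delta'$ at most once.

If $\Delta'$ is reducible over $L''$, it consists of two $\QQ$-linearly proportional curves that meet at one point. The pencil that they generate is resolved by a weighted blow-up of this point, whose exceptional divisor $P$ is a log canonical place of $(S',\Delta')$. The log canonical divisor is negative on the fibers, so these are rational and meet $P$ once. We have $\ord_P(D')<0$, and (\ref{compare}) gives $a_L^s(P)<0$.

It remains to treat the case when $\Delta'=C$ is irreducible over $L''$, so that $a_L^s(C)<0$. Write $-(K_{S'}+C)\equiv bC$. Admissibility gives $a_L^{1-q}(C)\geq-b$, hence $b>2$ by Lemma~\ref{concave}.

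Let $C_1$ be a geometric component of $C$. Suppose that it contains $e\leq1$ nodes of $C$, and singular points of $S'$ of orders $n_i$. We have
$$b\,(C\cdot C_1)=2-e-\sum_i\Big(1-\frac1{n_i}\Big),\qquad (C\cdot C_1)\geq\frac1{{\rm lcm}(n_i)}.$$
This gives $b\leq2$ if $e=1$. It also gives $b\leq2$ if there are three singular points, since their orders then form a Platonic triple. Therefore $C=C_1$, and it has two marked points of orders $n_1\geq n_2\geq1$. Since $n_1=n_2$ would again give $b\leq2$, we have $n_1>n_2$.

On the minimal resolution, $C$ and the exceptional curves over the two points form a chain of smooth rational curves. Add a transverse curve germ at each end. The self-intersection numbers determine a sequence of primitive vectors in $\ZZ^2$, as for the boundary of a toric surface. If $v_C$, $v_1$, $v_2$ correspond to $C$ and to the two germs, then $(C^2)v_C+v_1/n_1+v_2/n_2=0$. Hence
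$$-v_2=n_2(C^2)\,v_C+\frac{n_2}{n_1}\,v_1$$
defines a monomial divisor $P$ over the first point, with $A_{(S',C)}(P)=n_2/n_1$. By (\ref{compare}), we have $a_L^s(P)<1$. The first point is rational, and we may choose its germ, and hence $P$, over $L''$.

Extract $P$ by toric blow-ups. On the toric surface, the curves whose vectors lie strictly between $v_2$ and $-v_2$, on the side of $v_C$, support a fiber of the projection along $v_2$. The same combination $F_0$ on our surface has intersection number $0$ with each of its components. It also satisfies $(K\cdot F_0)=-2$ and $(P\cdot F_0)=1$. Since the surface is geometrically rational, $|F_0|$ is a base point free pencil of rational curves. The curve $C$ and all exceptional curves other than $P$ are vertical, so this is the required pencil.
\end{proof}

\begin{lemma}\label{last}
Let $L$ be a $\CC^*$-stable subfield of transcendence degree one over $\CC$. If $L$ is $(q,M)$-good, then $\epsilon\geq q/(M+1)$.
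\end{lemma}

\begin{proof}
If $\CC^*$ acts trivially on $L$, then the shift by $-1$ of the trivial valuation is trivial on $L$. The value of $a^{1-q}$ on it is $\epsilon-q$, hence $\epsilon\geq q$.

Otherwise $L=\CC(z)$, with $z$ of weight $\gamma>0$, and $\gamma\geq q-\epsilon$ by Lemma~\ref{weight}. Let $\alpha(p,r)$ be the value of $\widetilde a_L$ on the monomial valuation with weights $p$ and $r$ on $z$ and $y$. As in (\ref{three}), we have
$$\alpha(-1,0)\geq0\geq\alpha(0,1),\qquad\epsilon=\gamma\,\alpha(-1,0)-\alpha(0,1),$$
where the second inequality comes from the divisor $y=0$. Hence $\epsilon\geq\min\{\gamma,1\}/M\geq(q-\epsilon)/M$.
\end{proof}

\section{The gap in dimension five}

We first record some elementary facts about Euler's function:
\begin{equation}\label{euler}
\begin{gathered}
\phi(M)<432\ \Rightarrow\ M\leq1806,\qquad\phi(M)<576\ \Rightarrow\ M<2520,\\
\phi(M)\leq835\ \Rightarrow\ M\leq3653,\qquad\phi(M)<5760\ \Rightarrow\ M\leq\tfrac{77}{16}\phi(M),\\
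\phi(M)<92160\ \Rightarrow\ M<5.214\,\phi(M).
\end{gathered}
\end{equation}
In the last two cases $M$ has at most five, respectively six, prime factors. If $M$ has at most four prime factors, then $M/\phi(M)\leq35/8$, and this ratio is at most $33/8$ unless $210$ divides $M$. The only integers with five prime factors and $\phi(M)\leq835$ are $2310$, $2730$, and $3570$, for which $\phi$ equals $480$, $576$, and $768$. This gives the first three cases.

\begin{proof}[Proof of Theorem~\ref{main}]
The thresholds of holomorphic germs are the same as those of polynomials (see \cite{dFM} and \cite{Kol3}). By \cite{dFEM}, we may choose a polynomial $f$ such that $c=\lct_0(f)$ is the largest element of $\mathcal{HT}_5$ less than $1$. We assume that $\epsilon<1/u_5$ and derive a contradiction.

If a log canonical center through the origin had positive dimension, a general hyperplane section would show that $c\in\mathcal{HT}_4$. We would then have $c+1/k\in\mathcal{HT}_5$ for $k\gg0$, contrary to the choice of $c$. Hence we are in the setting of \S 2.

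\smallskip
\noindent\textbf{Step 1: the volume is large.} We claim that
\begin{equation}\label{large}
(1-\tau)^4\vol>625000.
\end{equation}
If not, apply Theorem~\ref{monodromy} with $x'_i=x_i$ and $b_i=\tau$. We have $\mu\leq625000\tau$, and also $\mu\leq6\tau^{-3}$ by Lemma~\ref{derivatives}, so $\mu<92160$. Now (\ref{euler}) gives $M<u_5\tau$, hence $\epsilon>1/u_5$. This proves the claim.

Lemma~\ref{derivatives} and (\ref{large}) imply
\begin{equation}\label{tau}
\tau<0.052,\qquad\text{and}\qquad\tau<0.0204\ \text{ if }w_1\leq1/3.
\end{equation}
Suppose that $r_4\geq1/300$. By (\ref{budget}), we may apply Lemma~\ref{product} with
$$w^*=\big(\tfrac12,\tfrac13,\tfrac17,\tfrac1{42}-\tfrac1{300},\tfrac1{300}-\epsilon\big).$$
Proposition~\ref{volume} then gives $\vol<616000$, contradicting (\ref{large}). Therefore
$$r_4<\tfrac1{300},\qquad w_4=r_3-r_4>0.02047>w_5.$$
In particular, the field $L_4$ is defined.

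\smallskip
\noindent\textbf{Step 2: estimates for $\mu$.} In every application of Theorem~\ref{monodromy} we must have
\begin{equation}\label{432}
\mu\geq432.
\end{equation}
Indeed, otherwise $M\leq1806$, so $1806\,\epsilon\geq\frac1{1806}-\epsilon$, which says that $\epsilon\geq1/u_5$.

Suppose that $\tau<w_4$ and that $r_j\geq\rho_j$ for $j\leq3$. Put $\omega=\rho_3-\frac1{300}$. Proposition~\ref{volume} and Lemma~\ref{product} allow us to take
$$\mu\leq\frac{(1-\omega)^4}{(1-\rho_1)(\rho_1-\rho_2)(\rho_2-\rho_3)\,\omega}.$$
We will use the following four cases.
\begin{equation}\label{values}
\begin{array}{c|cccc}
(\rho_1,\rho_2,\rho_3)&(\frac23,\frac13,\frac1{15})&(\frac23,\frac13,\frac1{42})&(\frac12,\frac3{10},\frac1{10})&(\frac12,\frac16,\frac1{18})\\[1mm] \hline
\mu\leq&411&1308&345&835
\end{array}
\end{equation}
In each of them the condition $\tau<w_4$ follows from (\ref{tau}).

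\smallskip
\noindent\textbf{Step 3: the case $w_1\leq1/3$.} Here $r_1\geq2/3$ and $r_2\geq1/3$. The first entry of (\ref{values}) and (\ref{432}) give $r_3<1/15$. The second entry gives $M\leq6295$, so that
$$\tau\leq M\epsilon<0.00193,\qquad w_4\geq r_3-\tau-\epsilon>r_3-0.00194.$$
We apply Lemma~\ref{coordinates} with $w=\frac13-r_3\leq w_3$. We have $k\leq15$, so the mean $e$ of $e_1,e_2,e_3$ is at most $35\tau<0.0676$. Since $\delta\leq9/(ww_4)$ by Lemma~\ref{product}, we may take
$$\mu\leq\frac{9\,(\frac23+r_3+e)^3}{\frac13-r_3}\Big(\frac1{r_3-0.00194}-1\Big).$$
The right-hand side is decreasing in $r_3$ on $[\frac1{42},\frac1{15}]$.

If $\dv(\bar x_5)$ is reduced, then $e=0$ and we get $\mu<429$, contradicting (\ref{432}). Otherwise we get $\mu<567$, so $M<2520$, and we may take $m\geq2$ in Theorem~\ref{monodromy}. It follows that
$$\epsilon\geq\frac{2}{2520\cdot2522}>\frac1{u_5},$$
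which is again a contradiction.

\smallskip
\noindent\textbf{Step 4: the case $w_1>1/3$.} We construct four successive steps
$$L_0\supset L^{(1)}\supset L^{(2)}\supset L^{(3)}\supset L_4.$$

The first piece of the Harder--Narasimhan filtration either has rank one, with $r_1<2/3$, or has rank two, with $r_2<1/3$. In both cases Proposition~\ref{existence} gives a step $L^{(1)}$ from $L_0$. It is $(\frac12,2)$-good, and it contains all the fields $L_j$ that are defined, for $j\geq1$.

By the third entry of (\ref{values}) and (\ref{432}), we have $r_2<\frac3{10}$ or $r_3<\frac1{10}$. We claim that in fact
$$\big(w_2>w_3\text{ and }r_2<\tfrac3{10}\big)\qquad\text{or}\qquad\big(w_3>w_4\text{ and }r_3<\tfrac1{10}\big).$$
If $r_3\geq\frac1{10}$, then $r_2<\frac3{10}$ and $w_3<\frac15<w_2$. If $r_3<\frac1{10}$ and $w_3=w_4$, then $r_2<\frac15$, and so $w_2>\frac3{10}>w_3$. This proves the claim. Applying Proposition~\ref{existence} to $L_2$ or to $L_3$, we obtain a step $L^{(2)}$. It is $(\frac16,6)$-good, and it contains $L_4$, as well as $L_3$ when this is defined.

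If $r_3<\frac1{18}$, then $w_3>\frac19>w_4$, and $L^{(3)}=L_3$ is a step by Proposition~\ref{existence} i). Since a $(q,M)$-good field has $r\geq q$, we are then in the case $T\leq2$ of Example~\ref{table}. If $r_3\geq\frac1{18}$, we obtain a step $L^{(3)}\supset L_4$ from Proposition~\ref{existence} ii), because $r_4<\frac1{78}$. In both cases $r_4<\frac1{84}$, so $L_4$ is a step from $L^{(3)}$.

Suppose first that $L^{(3)}$ is $(\frac1{42},42)$-good. By Proposition~\ref{step}, the field $L_4$ is $(T/M,M)$-good, where $M=42(42+T)$ and $1\leq T\leq42$. Lemma~\ref{last} gives
$$\epsilon\geq\frac{T}{M(M+1)}\geq\frac1{1806\cdot1807}=\frac1{u_5},$$
since the middle term increases with $T$ in this range. This is a contradiction.

In the remaining cases of Example~\ref{table} we have $r_3\geq\frac1{18}$. Hence $\tau<w_4$, and $L_4=\CC(\bar x_5)$. By Proposition~\ref{step}, this field is good with
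$$q\geq\min\Big\{\frac1{18\cdot49},\ \frac1{15\cdot55},\ \frac5{66\cdot67}\Big\}>\frac1{885}.$$
Lemma~\ref{weight} gives $\tau>\frac1{885}-\epsilon$. On the other hand, the last entry of (\ref{values}), together with (\ref{euler}) and Theorem~\ref{monodromy}, gives $\epsilon\geq\tau/3653$. We conclude that
$$\epsilon>\frac1{885\cdot3654}>\frac1{u_5}.$$
This contradiction completes the proof.
\end{proof}

\begin{thebibliography}{dFEM}

\bibitem[Amb]{Amb} F.~Ambro, Variation of log canonical thresholds in linear systems, Int. Math. Res. Not. (2016), 4418--4448.

\bibitem[AKN]{AKN} G.~Averkov, J.~Kr\"umpelmann and B.~Nill, Largest integral simplices with one interior integral point: solution of Hensley's conjecture and related results, Adv. Math. \textbf{274} (2015), 118--166.

\bibitem[Ber]{Ber} I.~N.~Bernstein, The analytic continuation of generalized functions with respect to a parameter, Funct. Anal. Appl. \textbf{6} (1972), 273--285.

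\bibitem[BDY]{BDY} P.~Bie, P.~Du and Z.~Yu, Sharp polynomial upper bounds for anticanonical volumes, arXiv:2610.10537.

\bibitem[BY]{BY} P.~Bie and Z.~Yu, Sharp anticanonical volume bounds for Gorenstein Fano fourfold of Picard number one, arXiv:2610.09419.

\bibitem[CP]{CP} F.~Campana and M.~P\u{a}un, Foliations with positive slopes and birational stability of orbifold cotangent bundles, Publ. Math. IH\'ES \textbf{129} (2019), 1--49.

\bibitem[dFEM]{dFEM} T.~de Fernex, L.~Ein and M.~Musta\c{t}\u{a}, Shokurov's ACC conjecture for log canonical thresholds on smooth varieties, Duke Math. J. \textbf{152} (2010), 93--114.

\bibitem[dFM]{dFM} T.~de Fernex and M.~Musta\c{t}\u{a}, Limits of log canonical thresholds, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 491--515.

\bibitem[Fil]{Fil} S.~Filipazzi, On a generalized canonical bundle formula and generalized adjunction, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{21} (2020), 1187--1221.

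\bibitem[Fuj]{Fuj} O.~Fujino, Higher direct images of log canonical divisors, J. Differential Geom. \textbf{66} (2004), 453--479.

\bibitem[FM]{FM} O.~Fujino and S.~Mori, A canonical bundle formula, J. Differential Geom. \textbf{56} (2000), 167--188.

\bibitem[HMX]{HMX} C.~D.~Hacon, J.~McKernan and C.~Xu, ACC for log canonical thresholds, Ann. of Math. \textbf{180} (2014), 523--571.

\bibitem[HS]{HS} Y.~He and V.~V.~Shokurov, On the gap of thresholds, arXiv:2610.30020.

\bibitem[KM]{KM} S.~Keel and J.~McKernan, Rational curves on quasi-projective surfaces, Mem. Amer. Math. Soc. \textbf{140} (1999), no. 669.

\bibitem[Kol1]{Kol1} J.~Koll\'ar, Log surfaces of general type; some remarks, in \emph{Classification of algebraic varieties}, Contemp. Math. \textbf{162}, Amer. Math. Soc., 1994, 261--275.

\bibitem[Kol2]{Kol2} J.~Koll\'ar, Singularities of pairs, in \emph{Algebraic geometry, Santa Cruz 1995}, Proc. Sympos. Pure Math. \textbf{62}, Amer. Math. Soc., 1997, 221--287.

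\bibitem[Kol3]{Kol3} J.~Koll\'ar, Which powers of holomorphic functions are integrable?, arXiv:0805.0756.

\bibitem[LX]{LX} C.~Li and C.~Xu, Stability of valuations and Koll\'ar components, J. Eur. Math. Soc. \textbf{22} (2020), 2573--2627.

\bibitem[Lip]{Lip} J.~Lipman, Rational singularities, with applications to algebraic surfaces and unique factorization, Publ. Math. IH\'ES \textbf{36} (1969), 195--279.

\bibitem[LZ]{LZ} K.~Lyu and K.~Zhang, Quantized volume comparison for Fano manifolds, II, arXiv:2608.17397.

\bibitem[Mal]{Mal} B.~Malgrange, \emph{\'Equations diff\'erentielles \`a coefficients polynomiaux}, Progr. Math. \textbf{96}, Birkh\"auser, 1991.

\bibitem[Mus]{Mus} M.~Musta\c{t}\u{a}, Toward an inductive description of singularities of pairs, J. Algebraic Geom. \textbf{20} (2011), 263--293.

\bibitem[Ree]{Ree} D.~Rees, Degree functions in local rings, Proc. Cambridge Philos. Soc. \textbf{57} (1961), 1--7.

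\bibitem[Sou]{Sou} K.~Soundararajan, Approximating 1 from below using $n$ Egyptian fractions, arXiv:math/0502247.

\end{thebibliography}

\end{document}
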